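\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\bL}{\bar\Lambda}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Unique ergodicity for the undamped compressible Euler equations]{Unique ergodicity and exponential mixing for the randomly kicked isentropic compressible Euler equations without damping}
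\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isentropic Euler equations on the one-dimensional torus, with no damping and no viscosity, driven by independent bounded random kicks of small amplitude $\varepsilon$. For every adiabatic exponent $\gamma\ge1$, we prove that there is exactly one invariant measure in a $BV$ neighborhood of the state of rest whose size does not depend on $\varepsilon$. Two solutions driven by the same noise approach each other exponentially in $L^1$, at the optimal rate $\varepsilon^{2/3}$, and the stationary solution is a function of the past of the noise. It is enough to force one Fourier mode. This extends the one force--one solution principle of E, Khanin, Mazel and Sinai from the Burgers equation to a hyperbolic system in which shocks are the only dissipation. We also identify the stationary state as $\varepsilon\to0$: each rescaled acoustic component converges in law to the invariant measure of the white-forced Burgers equation. The proof uses a coordinate between the Eulerian and the Lagrangian one, in which the flow is almost an $L^1$ contraction for times much longer than the time of shock formation.
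\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the long-time statistics of the randomly forced compressible Euler equations
\begin{equation}\label{main}
\begin{cases}
\partial_t\rho+\partial_xq=0,\\[2pt]
\partial_tq+\partial_x\Big(\dfrac{q^2}{\rho}+p(\rho)\Big)=\varepsilon\displaystyle\sum_{n}\rho f_n\,\delta(t-n),
\end{cases}
\qquad x\in\T=\R/\Z .
\end{equation}
Here $\rho$ is the density, $q=\rho u$ is the momentum, and we write $U=(\rho,q)$. The total mass is one and the total momentum is zero, so the state of rest is $\bar U=(1,0)$. The pressure is smooth near $\rho=1$, and we assume that
\begin{equation}\label{pressure}
c_0^2:=p'(1)>0,\qquad b:=\frac12+\frac{p''(1)}{4p'(1)}>0 .
\end{equation}
Every law $p=\kappa\rho^\gamma$ with $\kappa>0$ and $\gamma\ge1$ is allowed, with $b=(\gamma+1)/4$. The time between kicks has been scaled to one, so $c_0>0$ is the distance that sound travels in that time.

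\subsection{The stochastic noise}
At each integer time $n$ the density is unchanged and the velocity receives a kick:
\begin{equation}\label{kick}
u(n)=u(n-)+\varepsilon f_n,\qquad f_n(x)=g_n\big(x,U(n-,x)\big)-\int_\T\rho\, g_n\big(x',U(n-,x')\big)\,dx' .
\end{equation}
The last term keeps the total momentum equal to zero. The $g_n$, $n\in\Z$, are independent and identically distributed random functions of $x\in\T$ and of $U$ in a fixed neighborhood of $\bar U$. We set
\[
g_n^0=g_n(\cdot,\bar U)-\int_\T g_n(x,\bar U)\,dx,\qquad \alpha_k^2=\E\big|\widehat{g_n^0}(k)\big|^2,
\]
and make the following assumptions.
\begin{itemize}
\item[(N1)] $\E g_n^0=0$. The supremum and Lipschitz norms of $g_n$, and the $H^5(\T)$ norm of $g_n^0$, are bounded by a deterministic constant.
\item[(N2)] The set of forced modes $\{k\ge1:\alpha_k\neq0\}$ has greatest common divisor one.
\item[(N3)] The covariance of $g_n^0$ is translation invariant, or $c_0$ is irrational.
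\end{itemize}
One example is $g_n=\cos2\pi(x-\theta_n)$ with $\theta_n$ uniform on $\T$. For irrational $c_0$, another is $g_n=\pm\sin2\pi x$ with signs given by a fair coin. By reflection, the second example includes a gas in a closed tube.

\subsection{Entropy solutions}
We work in the sets
\[
\cX_a=\Big\{U\in BV(\T):\ \int_\T\rho\,dx=1,\ \int_\T q\,dx=0,\ \TV(U)\le a\Big\},
\]
which are compact in $L^1(\T)$. We recall the classical theory for a strictly hyperbolic, genuinely nonlinear system near a constant state \cite{Br,BD,G}. A datum that is close to this state in $BV$ has exactly one weak solution that is continuous in $L^1$, has small variation, and has only Lax admissible shocks. This solution is the limit of front tracking approximations, and it is a Lipschitz function of the datum in $L^1$. By finite speed of propagation, these facts hold on the torus on time intervals of length one.

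A \textbf{solution} of \eqref{main} is a function that is such an entropy solution on each interval $[n,n+1)$ and satisfies \eqref{kick}. Random initial data are always independent of the later kicks, so $(U(n))_{n\ge0}$ is a Markov chain.

\subsection{Statistically stationary solutions and main results}

\begin{definition}
A solution is \textbf{statistically stationary} if the law of $U(n)$ is the same for all $n$. This law is then called an \textbf{invariant measure}.
\end{definition}

Throughout, $c$ and $C$ are positive constants that depend only on $p$ and on the law of $g_n$.

\begin{theorem}[Main theorem]\label{thm1}
Assume \eqref{pressure} and (N1)--(N3). There are $\delta_0,\varepsilon_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item Every $U_0\in\cX_{\delta_0}$ has a global solution, and
\begin{equation}\label{tv}
\TV(U(t))\le C\big(\min\{\TV(U_0),t^{-1}\}+\sqrt\varepsilon\big).
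\end{equation}
\item Solutions with data $U_0,\tilde U_0\in\cX_{\delta_0}$ and the same kicks satisfy
\begin{equation}\label{sync}
\E\|U(t)-\tilde U(t)\|_{L^1}\le Ce^{-c\varepsilon^{2/3}t}\|U_0-\tilde U_0\|_{L^1},\qquad t\ge0 .
\end{equation}
\item There is exactly one invariant measure $\mu_\varepsilon$ on $\cX_{\delta_0}$. For every $U_0\in\cX_{\delta_0}$ and every $1$-Lipschitz function $\varphi$ on $L^1$,
\[
\Big|\E\varphi(U(n))-\int\varphi\,d\mu_\varepsilon\Big|\le Ce^{-c\varepsilon^{2/3}n}.
\]
\item There is a solution $U^*$, defined for all $t\in\R$, such that $U^*(n)$ has law $\mu_\varepsilon$ and is a fixed measurable function of $(g_n,g_{n-1},\dots)$. For every $U_0\in\cX_{\delta_0}$, almost surely, $\|U(t)-U^*(t)\|_{L^1}$ tends to zero exponentially.
\end{enumerate}
\end{theorem}

The gas receives about $\varepsilon^{-2/3}$ kicks during one relaxation time, so on that scale the force is close to a white noise. Consider the inviscid Burgers equation
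\begin{equation}\label{burgers}
d\omega+\partial_x\Big(\frac b2\omega^2\Big)d\tau=\sqrt2\sum_{k\ge1}\alpha_k\big(\cos(2\pi kx)\,dW_k+\sin(2\pi kx)\,dW_k'\big),\qquad\int_\T\omega\,dx=0,
\end{equation}
where $W_k,W_k'$ are independent Brownian motions. By \cite{EKMS}, it has a unique invariant measure $\mathfrak m$, and the law of $\omega(\tau)$ converges to $\mathfrak m$ as $\tau\to\infty$.

\begin{theorem}\label{thm2}
Let $(\rho,\rho u)$ have law $\mu_\varepsilon$. As $\varepsilon\to0$, each of the two fields $\varepsilon^{-2/3}\big(u\pm c_0(\rho-1)\big)$ converges in law in $L^1(\T)$ to $\mathfrak m$. If both alternatives in (N3) hold, the pair converges to $\mathfrak m\otimes\mathfrak m$.
\end{theorem}

\begin{remark}[Shocks]
Suppose that $\E g_n(x,U)=0$ for all $x$ and $U$. Each kick then raises the mean energy by $\frac{\varepsilon^2}2\E\int\rho f_n^2\,dx\ge c\varepsilon^2$. The stationary solution loses the same amount between kicks, and a $BV$ solution can lose energy only at shocks. Thus shocks are present in the stationary regime and balance the whole input of energy.
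\end{remark}

\begin{remark}[Scope]
The kicks are small and bounded, and uniqueness is proved within $\cX_{\delta_0}$. These restrictions keep the gas in the regime where the Cauchy problem is known to be well posed for $\gamma>1$. A Gaussian white noise would eventually drive it out of this regime. We make no claim about that case, or about stationary solutions of large variation.
\end{remark}

\subsection{Significance of the results and earlier work}
For the randomly forced inviscid Burgers equation, E, Khanin, Mazel and Sinai \cite{EKMS} proved that the force determines a unique stationary solution. Their theory has been extended to kicks \cite{BFK}, to higher dimensions \cite{IK} and to general scalar fluxes \cite{DV}, and exponential rates are known \cite{Bor,BK}. These works rely on the Lax--Oleinik formula or on the $L^1$ contraction property. The Euler system has neither.

Berthelin and Vovelle \cite{BV} constructed martingale solutions of the stochastic isentropic Euler equations and raised the question of invariant measures. Kuan, Tawri and Trivisa \cite{KTT}, whose paper is our starting point, constructed statistically stationary solutions for white noise of any size in the presence of linear damping. They name invariant measures for the undamped equations as the eventual goal, and they describe the convergence of laws to a stationary law as the expected behavior. For the damped system with a weak noise that vanishes at rest, solutions converge to the constant state \cite{DKTCT}. Invariant measures for classical solutions of damped Euler equations in higher dimensions are studied in \cite{KTW}. For viscous compressible fluids, existence results can be found in \cite{BFHM,CGT,DPS}.

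To our knowledge, Theorem \ref{thm1} is the first uniqueness or mixing result for a genuinely nonlinear hyperbolic system in a stationary regime sustained by shocks. It does not follow from smallness and the known stability theory. On the torus, the $L^1$ theory of \cite{BLY} allows two solutions of variation $a$ to separate like $e^{Cat}$. Shocks erase differences at a rate that is also of order $a$. Both effects are quadratic in the amplitude, and making the force smaller does not favor one over the other.

Our proof has three parts.
\begin{itemize}
\item We use a combination of the Eulerian and Lagrangian coordinates in which each characteristic speed is, to first order, independent of the other wave family. We show that a suitable $L^1$ distance then grows only at the rate $a^2$. Since $a\le C\sqrt\varepsilon$ for large times, this rate is $O(\varepsilon)$.
\item We show that if all backward characteristics of one family come from a short arc, then the part of the difference that lay outside that arc has been destroyed.
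\item We show that the noise produces this configuration, for any prescribed arc, in a time of order $\varepsilon^{-2/3}$ and with probability bounded below. This gives contraction at the rate $\varepsilon^{2/3}\gg\varepsilon$.
\end{itemize}

Several tools come from earlier work. The change of coordinate is of the type studied by Wagner \cite{W}. The decay of the variation follows the idea of Glimm and Lax \cite{GL}; see also \cite{BC}. The use of the averaged matrix for $L^1$ stability is due to Hu and LeFloch \cite{HL}, and our control of fluxes through waves of the same family is a form of the estimate of Liu and Yang \cite{LY}. Localizing minimizers by a favorable realization of the force is the method of \cite{EKMS,IK,BK}. The approximation of weak waves by decoupled Burgers equations goes back to \cite{DM}.

\section{The approximate system}

We first change the space variable, and then describe the front tracking approximations on which all estimates are performed. The index $i\in\{1,2\}$ denotes a wave family, and $j=3-i$ always denotes the other one. We put $c_1=-c_0$ and $c_2=c_0$. The parameter $a$ is always smaller than a constant $a_0$, which is decreased finitely many times.

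\subsection{A coordinate that decouples the two families}
For $U\in\cX_a$, let $M$ be the primitive of $\rho-1$ with mean zero, and set
\begin{equation}\label{coord}
y=x+(1-b)M(x),\qquad \ell=\frac{\partial y}{\partial x}=1+(1-b)(\rho-1).
\end{equation}
This is a bi-Lipschitz homeomorphism of $\T$, and kicks do not change it. Along a solution $\partial_tM=-q$, because $q$ has mean zero. Hence $dy=\ell\,dx-(1-b)q\,dt$. A conservation law $\partial_tv+\partial_xF=0$ says that the form $v\,dx-F\,dt$ is closed, so it is equivalent to
\[
\partial_t(v/\ell)+\partial_y\big(F-(1-b)qv/\ell\big)=0 .
\]
Therefore, between kicks,
\begin{equation}\label{Vsys}
\partial_tV+\partial_y\cF(V)=0,\qquad V_i=\frac{q+c_i(\rho-1)}{\ell},
\end{equation}
for a smooth flux with $D\cF(0)=\operatorname{diag}(c_1,c_2)$. The two systems have the same wave curves and the same admissible shocks, so their entropy solutions correspond to each other \cite{W}.

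Let $\mathsf c=\sqrt{p'}$. The Riemann invariants
\[
w_i=u+(-1)^i\int_1^\rho\frac{\mathsf c(r)}r\,dr=V_i+O(|V|^2)
\]
will be regarded as functions of $(t,y)$. The characteristic speeds of \eqref{Vsys} are
\[
\Lambda_i=\ell\big(u+(-1)^i\mathsf c\big)-(1-b)q=bu+(-1)^i\ell\,\mathsf c .
\]
By \eqref{pressure}, $\mathsf c'(1)=(2b-1)c_0$, so that $\ell\,\mathsf c=c_0+bc_0(\rho-1)+O(|w|^2)$. Thus
\begin{equation}\label{speed}
\Lambda_i=c_i+bw_i+O(|w|^2).
\end{equation}
The coefficient in \eqref{coord} was chosen to remove the term in $w_j$ from this expansion.

For two states $V,V'$ with Riemann invariants $w,w'$, let $\bar A=\int_0^1D\cF(V+r(V'-V))\,dr$. Denote its eigenvalues by $\bL_i(w,w')$ and its left eigenvectors by $l_i=e_i+\vartheta_i(w,w')e_j$. These are smooth and symmetric in $(w,w')$, and $\bL_i$ is the Rankine--Hugoniot speed when the states are joined by an $i$-shock.

\begin{lemma}\label{structure}
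We have
\begin{equation}\label{Lbar}
\bL_i(w,w')=c_i+\frac b2(w_i+w_i')+r_i(w,w'),\qquad r_i(0)=0,\quad\nabla r_i(0)=0,
\end{equation}
and $\vartheta_i$, $\partial_{w_i}\vartheta_i$ and $\partial_{w_i'}\vartheta_i$ vanish at the origin.
\end{lemma}

\begin{proof}
Formula \eqref{Lbar} follows from symmetry, from $\bL_i(w,w)=\Lambda_i(w)$, and from \eqref{speed}. The $j$-th component of $l_i\bar A=\bL_il_i$ gives $\vartheta_i=\bar A_{ij}/(\bL_i-\bar A_{jj})$. Since $D\cF(0)$ is diagonal with distinct eigenvalues, $\bar A_{ij}(0)=0$ and $\partial_i\partial_j\cF_i(0)=\partial_j\Lambda_i(0)=0$. This proves the assertion about $\vartheta_i$.
\end{proof}

\begin{lemma}\label{equiv}
Let $U,\tilde U\in\cX_a$. Then $\TV(w)$ is comparable to $\TV(U)$, $\|V-\tilde V\|_{L^1(dy)}$ is comparable to $\|U-\tilde U\|_{L^1(dx)}$, and
\begin{equation}\label{means}
\int_\T V\,dy=0,\qquad |w|+|x-y|\le Ca,\qquad\Big|\int_\T w\,dy\Big|\le Ca^2 .
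\end{equation}
A kick adds $\varepsilon f_n$ to both $w_1$ and $w_2$. As functions of $y$, the profiles of the kicks satisfy
\begin{equation}\label{fbounds}
\TV(f_n)\le C,\qquad\|f_n-g_n^0\|_{L^\infty}\le Ca,\qquad\|f_n-\tilde f_n\|_{L^1}\le C\|V-\tilde V\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
The total variation is invariant under homeomorphisms, and \eqref{means} follows from the definitions. By \eqref{coord}, $\|y(\cdot)-\tilde y(\cdot)\|_{L^\infty}\le C\|U-\tilde U\|_{L^1}$. As a function of $y$, $M$ is a primitive of $(V_2-V_1)/(2c_0)$, and its mean is $\int M(1+(1-b)\partial_xM)\,dx=0$. Hence also $\|x(\cdot)-\tilde x(\cdot)\|_{L^\infty}\le C\|V-\tilde V\|_{L^1}$. The two distances are now comparable, because
\[
\|v\circ\psi-v\circ\tilde\psi\|_{L^1}\le C\TV(v)\|\psi-\tilde\psi\|_{L^\infty}
\]
for uniformly bi-Lipschitz maps $\psi,\tilde\psi$. The bounds \eqref{fbounds} follow from these facts and (N1).
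\end{proof}

\subsection{Front tracking}\label{ft}
We approximate a solution of \eqref{Vsys} by the front tracking method for $2\times2$ systems \cite{DiP,AC,Br}. For $\nu>0$, it gives a periodic piecewise constant function $V^\nu$ on a given finite time interval, with finitely many fronts and interactions. Superscripts $l,r$ denote left and right traces, and $[\,\cdot\,]$ denotes the right trace minus the left one.

\medskip\noindent\textbf{Fronts.} Each front belongs to a family $i$ and has strength $\sigma=[w_i]$. It is a shock if $\sigma\le0$ and a rarefaction front if $\sigma>0$. Its two states lie on the corresponding wave curve. With $s$ its speed,
\begin{equation}\label{front}
\sigma\le\nu,\qquad|[w_j]|\le C|\sigma|^3,\qquad|s-\bL_i(w^l,w^r)|\le\nu,\qquad|[\cF]-s[V]|\le C\nu|\sigma| .
\end{equation}

\noindent\textbf{Interactions.} After arbitrarily small changes of the speeds, fronts meet only in pairs and at non-integer times. Only newly created rarefactions are split into several fronts, and fronts of strength zero are kept. Thus every incoming front has exactly one outgoing \emph{successor} of its own family. If the incoming strengths are $\sigma,\sigma'$, the sum of the signed strengths in each family changes by at most
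\begin{equation}\label{cubic}
C|\sigma\sigma'|(|\sigma|+|\sigma'|).
\end{equation}
Let $\mathcal V(t)=\sum|\sigma|$, the sum being taken over one period. Glimm's estimate \cite{G}, applied on a domain of dependence, shows that on $[n,n+1)$ we have $\mathcal V\le C\mathcal V(n)$ and $\sum|\sigma\sigma'|\le C\mathcal V(n)^2$.

We recall why no non-physical fronts are needed. By Glimm's estimate, splitting occurs finitely often. Every other interaction replaces two fronts by a left-moving front followed by a right-moving one. Suppose that interactions accumulate at a point, and label the fronts by their order. Among the fronts that interact infinitely often near that point, the leftmost eventually moves left and the rightmost eventually moves right. They cannot both converge to the point.

\medskip\noindent\textbf{Kicks.} At time $n$ we add $\varepsilon f_n^\nu$ to both Riemann invariants. Here $f_n^\nu$ is a step function within uniform distance $\nu$ of the profile $f_n$ of the exact solution. It has variation at most $C$, and its jumps avoid the existing fronts. We then solve all Riemann problems, without splitting the successors of the existing fronts.

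\medskip
The \emph{defect} of a front leaving an interaction or a kick is the absolute difference between its strength and the sum of the strengths of its predecessors. For a newly created front this sum is zero. Let $\mathcal E$ be the sum of all defects in $(0,T]\times\T$. In Sections 2--5, $o(1)$ denotes a quantity that tends to zero with $\nu$, all other data being fixed.

\begin{lemma}\label{glimm}
Let $U(0)\in\cX_a$, and let $T\ge1$ be an integer with $\varepsilon T\le2a$ and $T\le a^{-3/2}$. Then the solution exists on $[0,T]$. Start $V^\nu$ from a step function within uniform distance $\nu$ of $V(0)$ and with no larger variation. Then $V^\nu\to V$ in $L^\infty(0,T;L^1)$, and for small $\nu$,
\begin{equation}\label{ftbounds}
\mathcal V(t)+\|w^\nu(t)\|_{L^\infty}\le Ca,\qquad\mathcal E\le C(\varepsilon+a^3)T .
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction over unit intervals. Suppose that $\mathcal V+\|w^\nu\|_{L^\infty}\le C_0a$ up to time $n<T$. The classical theory extends the solution, the approximations and their convergence to $[n,n+1]$. By \eqref{cubic} and Glimm's estimate, the interactions in each unit interval contribute at most $C(C_0a)^3$ to $\mathcal E$. A kick translates both states of an existing front by the same vector of size $O(\varepsilon)$, which produces defects $O(\varepsilon|\sigma|)$. It also creates new jumps of total size $O(\varepsilon)$. Hence, up to time $n+1$,
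\[
\mathcal V\le\mathcal V(0)+C(\varepsilon+C_0^3a^3)T\le Ca(1+C_0^3\sqrt a).
\]
Since $\int V^\nu dy=o(1)$, we also have $\|w^\nu\|_{L^\infty}\le C\mathcal V+o(1)$. The induction closes if $C_0$ is chosen large and then $a_0$ small.
\end{proof}

An \textbf{$i$-characteristic} of $V^\nu$ is a polygonal curve $\chi$ such that $|\dot\chi-\Lambda_i(w^\nu(t,\chi\pm))|\le C\nu$ for almost every $t$. One can be drawn backward from every point $(t,y)$. Indeed, for small $h>0$ the function $s\mapsto\Lambda_i(w^\nu(t-h,y-sh))-s$ passes from positive to negative values. It does so either inside a constant state or at a rarefaction front of the family $i$. We follow that direction until the next front, interaction or kick, and repeat. Between two consecutive interaction times the curve crosses each front at most once, so finitely many steps suffice.

\section{Uniform-in-time bounds on the total variation}

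Each kick adds $O(\varepsilon)$ to the variation. We show that the spreading of rarefactions compensates for this once the variation is larger than a multiple of $\sqrt\varepsilon$. The estimates of this section hold for every realization of the noise.

\begin{proposition}\label{decay}
There is $C_1\ge1$ such that, under the assumptions of Lemma \ref{glimm},
\[
\TV(U(T))\le C_1\big(T^{-1}+(\varepsilon+a^3)T\big).
\]
\end{proposition}

\begin{proof}
Fix $i$ and disjoint closed arcs $J_1,\dots,J_m$ of $\T$, lifted to $\R$. Let $\mathcal B_k(t)$ be the set of $i$-fronts at time $t$ whose chain of successors is in $J_k$ at time $T$. Fronts of one family do not cross. Hence $\mathcal B_k(t)$ consists of consecutive $i$-fronts, and the convex hulls of these sets are disjoint on $\T$. Let $d_k(t)$ be the length of the $k$-th hull, and let $S_k(t)$ be the sum of the signed strengths in $\mathcal B_k(t)$. Both are zero if the set is empty. By the definition of the defects,
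\begin{equation}\label{Sk}
\sum_kS_k(t)\ge\sum_kS_k(T)-\mathcal E .
\end{equation}

The function $d_k$ jumps only when new fronts are created, and then it jumps upward. Its derivative is the difference between the speeds of the last and the first front of $\mathcal B_k$. Let $\mathcal V_k$ be the total absolute strength of the fronts of both families in the hull. By \eqref{Lbar} and \eqref{front},
\[
\dot d_k\ge b\Big(S_k-\frac{\sigma_{\rm first}+\sigma_{\rm last}}2\Big)-Ca\mathcal V_k-C\nu\ge bS_k-Ca\mathcal V_k-C\nu .
\]
The final inequality is also valid when $\mathcal B_k$ has at most one element. We sum over $k$ and integrate in time. Since $\sum_kd_k(T)\le1$ and $\sum_k\mathcal V_k\le Ca$, \eqref{Sk} gives
\[
\sum_kS_k(T)\le\frac1{bT}+\mathcal E+Ca^2+Cm\nu .
\]
By \eqref{front}, the sum of the increments of $w_i^\nu(T)$ over the arcs differs from the left side by $O(a^3)$. Let $\nu\to0$ along a sequence for which $w^\nu(T)$ converges almost everywhere, taking the endpoints of the arcs among the points of convergence. The supremum of the resulting sums over all finite families of arcs is $\frac12\TV(w_i(T))$. The proposition follows from \eqref{ftbounds} and $a^2\le T^{-1}+a^4T$.
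\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(1)]
Let $K$ be a large constant, let $K\sqrt\varepsilon\le a\le\delta_0$, and put $T(a)=\lceil8C_1/a\rceil$. Then
\[
(\varepsilon+a^3)T(a)\le9C_1(K^{-2}+a)\,a .
\]
If $K$ is large and $\delta_0$ is small, Lemma \ref{glimm} and Proposition \ref{decay} apply. They show that a solution starting in $\cX_a$ stays in $\cX_{Ca}$ on $[0,T(a)]$ and belongs to $\cX_{a/2}$ at time $T(a)$. Take $\varepsilon_0\le(\delta_0/K)^2$. For $\TV(U_0)\le\delta\le\delta_0$, define
\begin{equation}\label{al}
a^{(k)}=\max\{2^{-k}\delta,K\sqrt\varepsilon\},\qquad t_0=0,\qquad t_{k+1}=t_k+T(a^{(k)}).
\end{equation}
By induction, the solution is global and has variation at most $Ca^{(k)}$ on $[t_k,t_{k+1}]$. As long as $a^{(k)}>K\sqrt\varepsilon$, we have $t_{k+1}\le C/a^{(k)}$. Taking $\delta=\TV(U_0)$ gives \eqref{tv}.
\end{proof}

\section{Continuous dependence over long times}

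In this section $U$ and $\tilde U$ are two solutions with the same kicks, $T\ge1$ is an integer, and
\begin{equation}\label{standing}
U(t),\tilde U(t)\in\cX_a\quad\text{for }0\le t\le T,\qquad\sqrt\varepsilon\le a,\qquad T\le a^{-2}.
\end{equation}
We restart both approximations from the exact solutions at all multiples of $\lceil1/a\rceil$. Lemma \ref{glimm} applies between restarts, and each restart changes $V^\nu$ and $\tilde V^\nu$ by $o(1)$ in $L^1$. We also arrange that fronts of $V^\nu$ and of $\tilde V^\nu$ meet only at isolated times.

With $l_h$ and $\bL_h$ evaluated at $(w^\nu,\tilde w^\nu)$, set
\[
z_h=l_h\cdot(\tilde V^\nu-V^\nu)\quad(h=1,2),\qquad\|z\|=\|z_1\|_{L^1}+\|z_2\|_{L^1}.
\]
Then $z=\mathsf M(w^\nu,\tilde w^\nu)(\tilde w^\nu-w^\nu)$, where $\mathsf M$ is a smooth matrix with $\mathsf M(0)=I$. Define the following measures on $(0,T]\times\T$:
\[
\pi_h=\partial_tz_h+\partial_y(\bL_hz_h),\qquad\pi_h'=\partial_t|z_h|+\partial_y(\bL_h|z_h|).
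\]
For a measure, $\|\cdot\|$ denotes the total variation.

\subsection{An almost contraction}

\begin{proposition}\label{stab}
Assume \eqref{standing}, and put $\eta=a+a^2T$. Then for $h=1,2$,
\begin{equation}\label{source}
\|\pi_h\|+\|(\pi_h')^+\|\le C\eta\|z(0)\|+o(1).
\end{equation}
In particular, for $0\le t\le t'\le T$,
\begin{equation}\label{almost}
\|z_h(t')\|_{L^1}\le\|z_h(t)\|_{L^1}+C\eta\|z(0)\|+o(1).
\end{equation}
Moreover, along every polygonal curve with $|\dot\chi-c_i|\le c_0/2$,
\begin{equation}\label{trans}
a^2\int|z_j(t,\chi(t)\pm)|\,dt\le C\eta\|z(0)\|+o(1).
\end{equation}
\end{proposition}

\begin{proof}
It suffices to treat $T\le\lceil1/a\rceil$, with $\eta$ replaced by $a$. Indeed, there are at most $1+aT$ intervals between restarts, and $(1+Ca)^{1+aT}\le C$.

\medskip\noindent\textbf{Step 1. Jump relations.}
Consider an $i$-front with strength $\sigma$ and speed $s$. Let $\varsigma=1$ if it belongs to $V^\nu$, and $\varsigma=-1$ if it belongs to $\tilde V^\nu$. Put
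\[
\phi_h=(\bL_h-s)z_h,\qquad R=a|z_j^l|+\nu,\qquad e=|\sigma|\big(|\phi_i^l|+R\big).
\]
We have $\phi_h=l_h\cdot J$, where
\[
J=(\bar A-s)(\tilde V^\nu-V^\nu)=\cF(\tilde V^\nu)-\cF(V^\nu)-s(\tilde V^\nu-V^\nu).
\]
By \eqref{front}, $|[J]|\le C\nu|\sigma|$, so that
\[
[\phi_i]=[\vartheta_i]J_j^l+O(\nu|\sigma|),\qquad[\phi_j]=[\vartheta_j]J_i^l+O(\nu|\sigma|).
\]
Since $\vartheta_h=O(a)$, we have $|J_i^l|\le C(|\phi_i^l|+a|z_j^l|)$ and $|J_j^l|\le C(|\phi_i^l|+|z_j^l|)$. Clearly $|[\vartheta_j]|\le C|\sigma|$, while Lemma \ref{structure} gives the better bound $|[\vartheta_i]|\le Ca|\sigma|$. Therefore
\begin{equation}\label{jump}
|[\phi_1]|+|[\phi_2]|\le Ce .
\end{equation}

We need two consequences of \eqref{Lbar}. If the front belongs to $V^\nu$, then by symmetry
\[
\bL_i^r-s=\bL_i(w^r,\tilde w)-\bL_i(w^r,w^l)+O(\nu)=\tfrac b2z_i^l+O(a|z^l|+\nu).
\]
For a front of $\tilde V^\nu$, the leading term has the opposite sign. Thus, for some $b'\in[b/4,b]$,
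\begin{equation}\label{gnl}
\bL_i^r-s=\varsigma b'z_i^l+O(R),\qquad\text{and also}\qquad\bL_i^r-\bL_i^l=\big(\tfrac b2+O(a)\big)\sigma .
\end{equation}

\noindent\textbf{Step 2. The absolute values.}
Along the front, the densities of $\pi_h$ and $\pi_h'$ with respect to $dt$ are $[\phi_h]$ and $[(\bL_h-s)|z_h|]$. Since $\bL_j-s$ has the same sign on both sides, the density of $\pi_j'$ is $O(e)$ by \eqref{jump}. Set $D=2|\phi_i^l|$ if $\bL_i^l>s>\bL_i^r$, and $D=0$ otherwise. We claim that
\begin{equation}\label{cases}
[(\bL_i-s)|z_i|]=-D+O(e),\qquad|\phi_i^l|\le\varsigma\phi_i^l+D+CR .
\end{equation}
There are three cases.
\begin{itemize}
\item If $(\bL_i^l-s)(\bL_i^r-s)\ge0$, the jump equals $\pm[|\phi_i|]=O(e)$. Multiplying the first formula in \eqref{gnl} by $\bL_i^l-s$ gives $\varsigma\phi_i^l\ge-CR$.
\item If $\bL_i^l>s>\bL_i^r$, the jump equals $-|\phi_i^l|-|\phi_i^r|=-D+O(e)$. The second assertion follows from the definition of $D$.
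\item If $\bL_i^l<s<\bL_i^r$, then \eqref{gnl} shows that $0<\sigma\le\nu$, that $|\bL_i^{l,r}-s|\le C\sigma$, and that $|z_i^l|\le CR$. Hence $|\phi_i^l|\le C\sigma R$, and both assertions follow.
\end{itemize}

Define
\[
Z=\sup_{t\le T}\|z(t)\|,\qquad\mathcal D=\int_0^T\sum D\,dt,\qquad\Sigma=\int_0^T\sum e\,dt+\sum_{n=1}^T\|z(n)-z(n-)\|,
\]
where the unlabeled sums run over the fronts of both approximations. We have shown that
\begin{equation}\label{pis}
\|\pi_h\|+\|(\pi_h')^+\|\le C\Sigma,\qquad\|\pi_h'\|\le\mathcal D+C\Sigma .
\end{equation}
Integrating $\pi_1'+\pi_2'$ also gives
\begin{equation}\label{Y}
Y:=Z+\mathcal D+\Sigma\le C\big(\|z(0)\|+\Sigma\big).
\end{equation}

\noindent\textbf{Step 3. Fluxes through one curve.}
Let $(\zeta,\pi)$ be $(z_h,\pi_h)$ or $(|z_h|,\pi_h')$, and let $\chi$ be a polygonal curve defined on a subinterval of $[0,T]$. Differentiating $\int_\chi^{\chi+1}(\frac12-y+\chi)\zeta\,dy$ in time gives, for either trace,
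\begin{equation}\label{curve}
\Big|\int\big((\bL_h-\dot\chi)\zeta\big)(t,\chi\pm)\,dt\Big|\le Z+\|\pi\|+TZ\sup|\bL_h-\dot\chi| .
\end{equation}
If $|\dot\chi-c_i|\le c_0/2$, then $\bL_j-\dot\chi$ has a fixed sign and is bounded away from zero. Taking $\zeta=|z_j|$ and using $aT\le2$, we obtain
\begin{equation}\label{trans1}
a\int|z_j(t,\chi\pm)|\,dt\le CY .
\end{equation}
Now suppose that $\chi$ runs along $i$-fronts of one of the two approximations. Then $\varsigma$ is constant along $\chi$, and $|\bL_i-\dot\chi|\le Ca$ on the whole torus. Taking $\zeta=z_i$ in \eqref{curve} gives $|\int_\chi\phi_i^l\,dt|\le CY$. Together with \eqref{cases} and \eqref{trans1}, this yields
\begin{equation}\label{own}
\int_\chi\big(|\phi_i^l|+R\big)\,dt\le CY+C\nu T .
\end{equation}

\noindent\textbf{Step 4. Summation over the fronts.}
We decompose the fronts into weighted curves, as in wave tracing \cite{Liu}. Each initial front starts a curve of weight $|\sigma|$. At an interaction or a kick, we continue as much of the incoming weight along the successor as its absolute strength allows, and stop the rest. If the incoming weight is too small, we start a new curve with the missing weight, which is at most the defect. Subdividing weights when necessary, we obtain finitely many curves, and the weights of those on a given front add up to $|\sigma|$.

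For each approximation, the total weight is at most $\mathcal V(0)+\mathcal E\le Ca$. Multiplying \eqref{own} by the weights and summing, we find
\[
\int_0^T\sum e\,dt\le CaY+o(1).
\]
At a kick, the formula $z=\mathsf M(\tilde w^\nu-w^\nu)$ and \eqref{fbounds} give $\|z(n)-z(n-)\|\le C\varepsilon Z+o(1)$. Since $\varepsilon T\le2a$, it follows that $\Sigma\le CaY+o(1)$. For small $a_0$, \eqref{Y} now gives
\[
\Sigma\le Ca\|z(0)\|+o(1),\qquad Y\le C\|z(0)\|+o(1).
\]
The proposition follows from \eqref{pis} and \eqref{trans1}.
\end{proof}

\subsection{Loss of memory}
The positive part of $z_i$ essentially crosses characteristics of $V^\nu$ only to the right, and those of $\tilde V^\nu$ only to the left. We combine this with the fact that $z_i$ has almost zero mean.

\begin{proposition}\label{memory}
Assume \eqref{standing}. Let $0\le t'<T$, and let $I$ be an interval of length $1/4$. Suppose that every $i$-characteristic $\chi$ of $V^\nu$ or of $\tilde V^\nu$ on $[t',T]$ satisfies $\chi(t')\in I+\Z$. Then
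\[
\|z_i(T)\|_{L^1(\T)}\le2\|z_i(t')\|_{L^1(I)}+C(1+aT)\eta\|z(0)\|+o(1).
\]
\end{proposition}

\begin{proof}
From each point $(T,y)$, $y\in\R$, choose backward characteristics $\chi_y$ of $V^\nu$ and $\tilde\chi_y$ of $\tilde V^\nu$, periodically in $y$. Define integers by $\chi_y(t')\in I+n(y)$ and $\tilde\chi_y(t')\in I+\tilde n(y)$. The function $n+\tilde n$ increases by two over a period. Hence there are points $y'<y\le y'+\nu$ with $(n+\tilde n)(y')<(n+\tilde n)(y)$. For these points,
\[
n(y'+1)\le\tilde n(y)\qquad\text{or}\qquad\tilde n(y'+1)\le n(y).
\]
Exchanging the two solutions changes the sign of $z$, so we may assume the first inequality.

Consider the region with left boundary $\tilde\chi_y$ and right boundary $\chi_{y'+1}$. It extends backward from time $T$ until the two curves meet, or until time $t'$. In the second case, the inequality $n(y'+1)\le\tilde n(y)$ forces its base to lie in a single translate of $I$. Its top covers $\T$ except for an arc of length at most $\nu$. Its width is at most $1+CaT$.

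We integrate the identity
\[
\partial_tz_i^++\partial_y(\bL_iz_i^+)=\tfrac12(\pi_i+\pi_i')
\]
over this region. By \eqref{source}, the right side contributes at most $C(1+aT)\eta\|z(0)\|+o(1)$. On the right boundary, \eqref{Lbar} gives $\bL_i-\dot\chi=b'z_i+O(a|z_j|+\nu)$ with $b'>0$. Since $|z_i|\le Ca$, the inflow there satisfies
\[
-(\bL_i-\dot\chi)z_i^+\le Ca^2|z_j|+C\nu .
\]
On the left boundary, the relative speed is $-b'z_i+O(a|z_j|+\nu)$, and the inflow has the same bound. By \eqref{trans},
\[
\int_\T z_i^+(T)\,dy\le\|z_i(t')\|_{L^1(I)}+C(1+aT)\eta\|z(0)\|+o(1).
\]
Finally, \eqref{means} and $\vartheta_i=O(a)$ give $|\int_\T z_i(T)\,dy|\le Ca\|z(0)\|+o(1)$. We conclude from $|z_i|=2z_i^+-z_i$.
\end{proof}

\section{Localization of backward characteristics}

We now show that the noise realizes the assumption of Proposition \ref{memory}. From here on,
\[
a=C_2\sqrt\varepsilon,\qquad N=\lceil\varepsilon^{-2/3}\rceil .
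\]
The constant $C_2\ge1$ is fixed so that solutions belong to $\cX_a$ from the first time $t_k$ in \eqref{al} at which $a^{(k)}=K\sqrt\varepsilon$. In particular, the solution starting from $\bar U$ always belongs to $\cX_a$.

\subsection{The noise on the slow time scale}
Let $G_n$ be the primitive of $g_n^0$ with mean zero, and define
\[
B_i(\tau,\xi)=\varepsilon N\sum_{1\le n\le\tau N}G_n(\xi+c_in).
\]

\begin{lemma}\label{clt}
As $\varepsilon\to0$, the process $B_i$ converges in law, locally uniformly in $\tau$ and with values in $C^3(\T)$, to a Wiener process $B$. This process has spatial mean zero, and $\partial_\xi B$ is the noise in \eqref{burgers}. If both alternatives in (N3) hold, then $(B_1,B_2)$ converges to two independent copies of $B$.
\end{lemma}

\begin{proof}
The summands are independent, centered and bounded in $H^6$, and $\varepsilon N^{3/2}\to1$. The covariance of the modes $k,k'\in\Z$ of $B_i(\tau)$ is
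\[
\varepsilon^2N^2\,\E\big[\hat G_1(k)\overline{\hat G_1(k')}\big]\sum_{n\le\tau N}e^{2\pi\mathrm i(k-k')c_in}.
\]
By (N3), this tends to $\tau\E|\hat G_1(k)|^2$ if $k=k'$, and to zero otherwise. Between $B_1$ and $B_2$, the frequency $k-k'$ is replaced by $k+k'$, so all cross-covariances tend to zero if both alternatives hold. The Lindeberg invariance principle gives the convergence of any finite set of modes. By Doob's inequality, the modes $|k|>m$ have a supremum in $H^4\subset C^3$ whose mean square is $O(m^{-4})$, uniformly in $\varepsilon$.
\end{proof}

\subsection{An approximate variational principle}
Consider a solution that stays in $\cX_a$ on $[0,2N]$, approximated with restarts as in Section 4. Fix $i$, let $\bar w(t)$ be the spatial mean of $w_i^\nu$, and put
\[
\omega(\tau,\xi)=N\big(w_i^\nu-\bar w\big)(N\tau,\xi+c_iN\tau),\qquad0\le\tau\le2 .
\]
A curve $\chi$ is rescaled to $X(\tau)=\chi(N\tau)-c_iN\tau$. Define its action by
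\[
\cA_{\tau_0,\tau_1}(X)=\int_{\tau_0}^{\tau_1}\frac{X'^2}{2b}\,d\tau+\varepsilon N\sum_{\tau_0<n/N\le\tau_1}G_n\big(X(n/N)+c_in\big).
\]
With $\beta=B_i-B_i(\tau_0)$, summation by parts shows that the last term equals
\begin{equation}\label{parts}
\beta(\tau_1,X(\tau_1))-\int_{\tau_0}^{\tau_1}\partial_\xi\beta(\tau,X)\,X'\,d\tau .
\end{equation}

\begin{lemma}\label{HJ}
If $\varepsilon$ is small, then for all small $\nu$ there is a periodic primitive $H(\tau,\cdot)$ of $\omega(\tau,\cdot)$ with the following property. For every polygonal curve and all $0\le\tau_0<\tau_1\le2$,
\[
H(\tau_1,X(\tau_1))-H(\tau_0,X(\tau_0))\le\cA_{\tau_0,\tau_1}(X)+1 .
\]
If $X$ is a rescaled $i$-characteristic, the left side is also at least $\cA_{\tau_0,\tau_1}(X)-1$.
\end{lemma}

\begin{proof}
By \eqref{Lbar} and \eqref{front}, the speed of an $i$-front is $c_i+\frac b2(w_i^l+w_i^r)+O(a^2)$. Across a $j$-front, $|[w_i]|\le Ca^2|\sigma|$. Thus, between integer times,
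\[
\partial_tw_i^\nu+\partial_y\Big(c_iw_i^\nu+\frac b2(w_i^\nu)^2\Big)
\]
is a measure in $y$ of mass at most $Ca^3$. At an integer time $n$, by \eqref{fbounds}, the jump of $w_i^\nu$ differs from $\varepsilon g_n^0$ by at most $Ca^3$ in $L^1$. Since $|\bar w|\le Ca^2$, the same two statements hold for $w_i^\nu-\bar w$. After rescaling,
\[
\partial_\tau(\omega-\partial_\xi B_i)+\partial_\xi\Big(\frac b2\omega^2\Big)
\]
is a measure on $(0,2]\times\T$ of mass at most $CN^2a^3\le C\varepsilon^{1/6}$.

Normalize $H$ by $\int_\T H(\tau)\,d\xi=-\frac b2\int_0^\tau\!\int_\T\omega^2$. Then $\partial_\tau(H-B_i)+\frac b2\omega^2$ is the spatial primitive of this measure with mean zero. Its integral along any curve is therefore $O(\varepsilon^{1/6})$. The chain rule gives
\[
H(\tau_1,X(\tau_1))-H(\tau_0,X(\tau_0))=\cA_{\tau_0,\tau_1}(X)-\int_{\tau_0}^{\tau_1}\frac{(X'-b\omega)^2}{2b}\,d\tau+O(\varepsilon^{1/6}),
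\]
where either trace of $\omega$ may be used. On a characteristic, $|X'-b\omega|\le CNa^2\le C\varepsilon^{1/3}$ by \eqref{speed}.
\end{proof}

\subsection{Favorable realizations of the noise}
Let $I_m=[m/4,(m+1)/4]$ for $m=0,1,2,3$.

\begin{proposition}\label{local}
There is $p_0>0$ such that the following holds for all small $\varepsilon$ and all $i$ and $m$. There are events
\[
E_i\in\sigma(g_1,\dots,g_N),\qquad E_{i,m}\in\sigma(g_{N+1},\dots,g_{2N}),
\]
each of probability at least $p_0$. On $E_i\cap E_{i,m}$, for every solution that stays in $\cX_a$ on $[0,2N]$ and all small $\nu$, every $i$-characteristic on $[N,2N]$ satisfies $\chi(N)\in I_m+c_iN+\Z$.
\end{proposition}

\begin{proof}
\textbf{Step 1. A quiet period.}
Let $E_i=\{\sup_{\tau\le1}\|B_i(\tau)\|_{C^1}<1\}$. On this event, \eqref{parts} gives
\[
\Big|\cA_{0,1}(X)-\int_0^1\frac{X'^2}{2b}\,d\tau\Big|\le1+\int_0^1|X'|\,d\tau .
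\]
Lemma \ref{HJ}, applied to a backward characteristic, gives $H(1,\xi)\ge\min H(0,\cdot)-C$. Applied to a straight line from the nearest minimum point of $H(0,\cdot)$, it gives $H(1,\xi)\le\min H(0,\cdot)+C$. Hence
\begin{equation}\label{osc}
\max H(1,\cdot)-\min H(1,\cdot)\le C .
\end{equation}

\noindent\textbf{Step 2. A deep potential well.}
By (N2), there is a finite set $\mathcal K$ of forced modes with greatest common divisor one. Let $\xi_m$ be the midpoint of $I_m$, and put
\[
\Psi(\xi)=\sum_{k\in\mathcal K}\big(1-\cos2\pi k(\xi-\xi_m)\big).
\]
Then $\Psi(\xi)$ is comparable to $\dist(\xi,\xi_m+\Z)^2$. For $L\ge2$, to be fixed below, let
\[
E_{i,m}=\Big\{\sup_{1\le\tau\le2}\Big\|B_i(\tau)-B_i(1)-(\tau-1)L^2\Big(\Psi-\int_\T\Psi\Big)\Big\|_{C^1}<1\Big\}.
\]
Write $Q_\tau(X)=\int_1^\tau\big(X'^2+L^2\Psi(X)\big)$. On $E_{i,m}$, by \eqref{parts},
\begin{equation}\label{AQ}
cQ_\tau(X)-C\le\cA_{1,\tau}(X)+(\tau-1)L^2\int_\T\Psi\le CQ_\tau(X)+C .
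\end{equation}
The constants in this step do not depend on $L$.

Let $X$ be a rescaled characteristic on $[1,2]$, and let $d(\tau)=\dist(X(\tau),\xi_m+\Z)$. Given $\tau\in[3/2,2]$, let $X_*$ rest at the point of $\xi_m+\Z$ nearest to $X(\tau)$ until time $\tau-1/L$, and then move at constant speed to $X(\tau)$. Then $Q_\tau(X_*)\le CLd(\tau)^2$. Lemma \ref{HJ} and \eqref{osc} give $\cA_{1,\tau}(X)\le\cA_{1,\tau}(X_*)+C$. By \eqref{AQ},
\begin{equation}\label{Qbound}
Q_\tau(X)\le C+CLd(\tau)^2 .
\end{equation}
Taking $\tau=2$ shows that $\int_1^2d^2\le C/L$. Hence $d(\tau_*)^2\le C/L$ for some $\tau_*\in[3/2,2]$. A second use of \eqref{Qbound} gives $Q_{\tau_*}(X)\le C$, and therefore
\[
d(1)^2\le d(\tau_*)^2+2\int_1^{\tau_*}d\,|X'|\le\frac CL+\frac CLQ_{\tau_*}(X)\le\frac CL .
\]
Fix $L$ so large that this implies $d(1)\le1/8$. Then $X(1)\in I_m+\Z$.

\medskip\noindent\textbf{Step 3. The probabilities.}
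Each event asks the increments of $B_i$ to stay in an open tube around a linear path that involves only finitely many forced modes. These tubes do not depend on $\varepsilon$, and they have positive probability for the Wiener process $B$. Lemma \ref{clt} and the portmanteau theorem give the lower bound $p_0$.
\end{proof}

\section{The invariant measure}

We now prove parts (2)--(4) of Theorem \ref{thm1}. In this section $z$ is formed from the exact solutions. It is the $L^1$ limit of its approximations at every time. By Lemma \ref{equiv}, $\|z\|$ is comparable to $\|U-\tilde U\|_{L^1}$.

\subsection{Contraction in the mean}

\begin{proposition}\label{contract}
Let $\varepsilon$ be small. If two solutions with deterministic data and the same kicks almost surely stay in $\cX_a$ on $[0,2N]$, then
\[
\E\|z(2N)\|\le\big(1-p_0^2/4\big)\|z(0)\| .
\]
\end{proposition}

\begin{proof}
Assumption \eqref{standing} holds with $T=2N$, and
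\[
\eta\le C\varepsilon^{1/3},\qquad(1+aT)\eta\le C\varepsilon^{1/6}.
\]
Fix $i$, and let $m$ be the first index for which
\[
\|z_i(N)\|_{L^1(I_m+c_iN)}\le\tfrac14\|z_i(N)\|_{L^1(\T)} .
\]
This index depends only on $g_1,\dots,g_N$. By independence, $E_i\cap E_{i,m}$ has probability at least $p_0^2$. On this event we apply Propositions \ref{local} and \ref{memory}, then \eqref{almost} on $[0,N]$, and let $\nu\to0$. The result is
\[
\|z_i(2N)\|_{L^1}\le\tfrac12\|z_i(0)\|_{L^1}+C\varepsilon^{1/6}\|z(0)\| .
\]
On the complement, \eqref{almost} gives the same inequality with $1$ in place of $\frac12$. Taking expectations and adding over $i$, we obtain
\[
\E\|z(2N)\|\le\big(1-p_0^2/2+C\varepsilon^{1/6}\big)\|z(0)\| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(2)]
Use \eqref{al} with $\delta=\delta_0$, and let $k_*$ be the first index with $a^{(k_*)}=K\sqrt\varepsilon$. The time $t_{k_*}$ is deterministic, and $t_{k_*}\le C\varepsilon^{-1/2}\le CN$. On $[t_k,t_{k+1}]$, Proposition \ref{stab} applies with variation $Ca^{(k)}$. It shows that $\|z\|$ grows at most by the factor $1+Ca^{(k)}$. The product of these factors over $k<k_*$ is bounded.

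After time $t_{k_*}$, both solutions stay in $\cX_a$. We apply Proposition \ref{contract} on consecutive intervals of length $2N$, conditioning on the past. Within each interval we use \eqref{almost}. This gives \eqref{sync}.
\end{proof}

\subsection{Existence, uniqueness and mixing}

\begin{proof}[Proof of Theorem \ref{thm1}(3) and (4)]
Let $U^{(m)}$ be the solution equal to $\bar U$ at time $-m$. It stays in $\cX_a$, which is contained in $\cX_{\delta_0}$ for small $\varepsilon$. The state $U^{(m+1)}(-m)$ is independent of the later kicks, so \eqref{sync} gives
\[
\E\|U^{(m+1)}(n)-U^{(m)}(n)\|_{L^1}\le Ce^{-c\varepsilon^{2/3}(n+m)},\qquad n\ge-m .
\]
This is summable in $m$. Hence, almost surely and for every $n\in\Z$, $U^{(m)}(n)$ converges in $L^1$ to a limit $U^*(n)\in\cX_a$. The limit is a fixed measurable function of $(g_n,g_{n-1},\dots)$. The flow over one unit of time is continuous in $L^1$, so these states belong to a solution defined on $\R$. Its law $\mu_\varepsilon$ at integer times is invariant.

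Since $U^*(0)$ is independent of $(g_n)_{n\ge1}$, \eqref{sync} gives
\[
\E\|U(n)-U^*(n)\|_{L^1}\le Ce^{-c\varepsilon^{2/3}n}\qquad\text{for every }U_0\in\cX_{\delta_0}.
\]
This proves the estimate in (3). Integrating that estimate against any invariant measure on $\cX_{\delta_0}$ and letting $n\to\infty$ shows that this measure equals $\mu_\varepsilon$. Finally, the series $\sum_ne^{c\varepsilon^{2/3}n/2}\|U(n)-U^*(n)\|_{L^1}$ has finite expectation. Together with Lipschitz dependence on unit intervals, this proves (4).
\end{proof}

\section{Passage to the limit: $\varepsilon\to0$}

We first compare the gas with a kicked Burgers equation on bounded intervals of slow time. We then use \eqref{sync}, which is uniform in $\varepsilon$ on that scale, to pass to the stationary state.

\begin{proof}[Proof of Theorem \ref{thm2}]
\textbf{Step 1. Comparison with the Burgers equation.}
Let $S\ge1$ be an integer, and let $U$ stay in $\cX_a$ on $[0,SN]$. Let $\omega_i$ be the entropy solution of
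\[
\partial_\tau(\omega_i-\partial_\xi B_i)+\partial_\xi\Big(\frac b2\omega_i^2\Big)=0,\qquad\omega_i(0)=N\Big(w_i(0)-\int_\T w_i(0)\,dy\Big).
\]
Let $\mathcal S_t$ be the $L^1$ contraction semigroup of the scalar flux $c_iv+\frac b2v^2$. The bounds on speeds and jumps in the proof of Lemma \ref{HJ}, together with $\sigma\le\nu$, show that for small $\nu$ and almost every $t$,
\[
\limsup_{h\downarrow0}h^{-1}\|w_i^\nu(t+h)-\mathcal S_hw_i^\nu(t)\|_{L^1}\le Ca^3 .
\]
The distance of a Lipschitz path from the trajectory of a contraction semigroup is at most the time integral of this quantity \cite[Theorem 2.9]{Br}. Each kick adds an error $Ca^3$, and the initial error is $Ca^2$. Letting $\nu\to0$, we obtain
\begin{equation}\label{compare}
\big\|Nw_i(N\tau,\cdot+c_iN\tau)-\omega_i(\tau)\big\|_{L^1}\le CS\varepsilon^{1/6},\qquad0\le\tau\le S .
\end{equation}
By \eqref{means}, the function $w_i$ of $y$ differs from the function $u+c_i(\rho-1)$ of $x$ by $O(a^2)=O(\varepsilon)$ in $L^1(\T)$. It therefore suffices to find the limit law of $Nw_i$.

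\medskip\noindent\textbf{Step 2. The size of the stationary solution.}
By the Lax--Oleinik formula, $\omega_i=\partial_\xi H_i$, where
\begin{equation}\label{LO}
H_i(\tau,\xi)=\min_{X(\tau)=\xi}\big(H_i(0,X(0))+\cA_{0,\tau}(X)\big).
\end{equation}
Let $\Gamma=1+\sup_{\tau\le1}\|B_i(\tau)\|_{C^3}$, and let $X$ be a minimizer for $\tau=1$. Compare it with a straight line that has the same endpoints modulo one. By \eqref{parts}, this gives $\int_0^1X'^2\le C\Gamma^2$. The competitors $X(\tau)\pm\tau h$ then give
\[
H_i(1,\xi+h)+H_i(1,\xi-h)-2H_i(1,\xi)\le C\Gamma^2h^2 .
\]
Hence $\|\omega_i(1)\|_{BV}\le C\Gamma^2$, whatever the initial datum. Doob's inequality gives $\E\Gamma^2\le C$. Applying \eqref{compare} to $U^*$, we conclude that
\begin{equation}\label{size}
\E\|U^*(0)-\bar U\|_{L^1}=\E\|U^*(N)-\bar U\|_{L^1}\le C\varepsilon^{2/3}.
\end{equation}

\noindent\textbf{Step 3. Identification of the limit.}
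Let $U$ now start from $\bar U$. By \eqref{sync} and \eqref{size},
\begin{equation}\label{unif}
N\,\E\|w_i(SN)-w_i^*(SN)\|_{L^1}\le Ce^{-cS}.
\end{equation}
Suppose that the forcing paths converge uniformly in $C^3$ on $[0,S]$. The minimizers in \eqref{LO} then have bounded kinetic action, so $H_i(S)$ converges uniformly by \eqref{parts}. The $BV$ bound of Step 2, applied on $[S-1,S]$, shows that $\omega_i(S)$ converges in $L^1$. For a Wiener path, \eqref{LO} with \eqref{parts} defines the solution of \eqref{burgers} \cite{EKMS}. By Lemma \ref{clt}, $\omega_i(S)$ therefore converges in law to the value at time $S$ of the solution of \eqref{burgers} with zero datum.

Call this limit law $\mathfrak m_S$. It is translation invariant, so the shift by $c_iSN$ in \eqref{compare} does not affect the limit, and $Nw_i(SN)$ converges in law to $\mathfrak m_S$. By \eqref{unif}, as $\varepsilon\to0$ the law of $Nw_i^*(0)$ is within bounded Lipschitz distance $Ce^{-cS}+o(1)$ of $\mathfrak m_S$. Since $\mathfrak m_S\to\mathfrak m$ as $S\to\infty$, the first assertion follows. The second follows in the same way from the joint convergence in Lemma \ref{clt}.
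\end{proof}

\begin{remark}[Optimality of the rate]
For zero datum, the energy inequality gives $\E\|\omega_i(\tau)\|_{L^2}^2\le C\tau$. By \eqref{compare}, the solution starting from rest is at mean distance at most $C(\sqrt\tau+\varepsilon^{1/6})\varepsilon^{2/3}$ from $\bar U$ up to time $\tau N$, for $\tau\le1$. By Theorem \ref{thm2}, the mean distance of $U^*(n)$ from $\bar U$ is at least $c\varepsilon^{2/3}$. In view of \eqref{size}, the rate $\varepsilon^{2/3}$ in \eqref{sync} cannot be replaced by one of larger order while keeping $C$ independent of $\varepsilon$.
\end{remark}

\end{document}
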